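\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\numberwithin{equation}{section}
\def\C{\mathbb C}\def\R{\mathbb R}\def\Z{\mathbb Z}\def\PP{\mathbb P}
\def\cA{\mathcal A}\def\cC{\mathcal C}\def\cD{\mathcal D}\def\cE{\mathcal E}
\def\cF{\mathcal F}\def\cO{\mathcal O}\def\cT{\mathcal T}\def\cU{\mathcal U}
\def\FM{\mathsf F}\def\e{\varepsilon}\def\vo{\mathbin{\bar\otimes}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\cone}{cone}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Stability conditions on all complex tori}
\author{Claude}
\date{Autonomous unpublished manuscript}
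\begin{abstract}
We construct a Bridgeland stability condition with central charge $-\int e^{-B-i\omega}\ch$ on every compact complex torus, algebraic or not, for every complexified K\"ahler class $B+i\omega$. It has the support property on the full lattice of Chern characters. The proof transports the problem to a power of an elliptic curve by a Fourier--Mukai transform with coefficients in a finite von Neumann algebra.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
Let $X$ be a compact K\"ahler manifold with trivial canonical bundle, and let $D^b(X)$ be the derived category of $\cO_X$-modules with bounded coherent cohomology. A basic expectation behind Bridgeland's theory \cite{Bri} is that a large complexified K\"ahler class determines a stability condition on $D^b(X)$ with central charge close to
\[
Z_{B,\omega}(\cE)=-\int_Xe^{-B-i\omega}\ch(\cE).
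\]
On a torus this formula should be exact, at every volume.

For projective manifolds, Li \cite{Li} recently proved that stability conditions always exist. Much less is known without a polarization. A non-algebraic torus has no hyperplane sections, and its coherent sheaves need not have locally free resolutions \cite{Voi}. Meinhardt \cite{Mei} treated the tori with no rational $(p,p)$-classes for $0<p<\dim X$, where the sheaves can be described explicitly. In this paper we solve the existence problem for all tori.

\subsection{Main result}
\begin{theorem}\label{main}
Let $X$ be a compact complex torus, $\omega$ a K\"ahler class and $B\in H^{1,1}(X,\R)$. There is a stability condition $\sigma$ on $D^b(X)$ with central charge $Z_{B,\omega}$ such that:
\begin{enumerate}
\item $\sigma$ has the support property on the lattice $\ch(K_0(X))\subset H^*(X,\mathbb Q)$;
\item $\sigma$ is invariant under translations and $\mathrm{Pic}^0(X)$, and all skyscraper sheaves are stable of phase $1$;
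\item $\dim\Ext^*(\cE,\cF)\le C\,m_\sigma(\cE)\,m_\sigma(\cF)$ for a constant $C$, where $m_\sigma$ is the mass.
\end{enumerate}
\end{theorem}

\subsection{Noncommutative motivations}
An isogeny transports stability conditions from one torus to another, but $X$ is rarely isogenous to a product. On the other hand, every real $(1,1)$-class on a torus is the slope of a projectively flat bundle whose fibres are modules over a $\mathrm{II}_1$ factor. Any two tori of dimension $n$ therefore carry an irrational Poincar\'e bundle, and we may compare $X$ with $Y=E^n$ for an elliptic curve $E$. Ranks then become real numbers and Harder--Narasimhan filtrations may be continuous. We have to construct such filtrations on $Y$, and show that for objects coming from $X$ they are finite and come from $X$.

\subsection{Outline of argument}
Part~\ref{p1} constructs stability conditions on $Y$ with coefficients in a factor (Proposition~\ref{Y}). Its main step is a product with $\PP^1$ which respects functors (Proposition~\ref{P1}).

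Part~\ref{p2} introduces the transforms between $X$ and $Y$. Proposition~\ref{res} resolves the identity of $X$ by functors which pass through $Y$.

Part~\ref{p3} descends truncations to $X$. Proposition~\ref{approx} approximates a truncation by complexes of infinite rank. These carry compact endomorphisms, and Proposition~\ref{descent} extracts a coherent truncation from an eigenspace.

Part~\ref{p4} deduces Theorem~\ref{main}.

\subsection{Relation to other works}
The central charge $Z_{B,\omega}$ was realized for algebraic classes on abelian surfaces in \cite{BriK3}, on abelian threefolds in \cite{MP,BMS}, and for product classes on products of elliptic curves in \cite{Liu}. The mass--Hom bounds of \cite{HLR} were established for Li's stability conditions in \cite{LLL}, and Cheng \cite{Che} deduced the full support property. All of these results assume projectivity. Besides \cite{Mei}, the closest analytic results are those of \cite{HMS} on generic K3 surfaces and two-dimensional tori.

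Part~\ref{p1} is an analogue of Liu's theorem \cite{Liu}, with a different proof because our hearts are not noetherian. It deforms the central charge in the spirit of \cite{Bri,Bay}, and then restricts to a subvariety as in \cite{Pol,Li}. The auxiliary filtration in Section~\ref{s:funct} is modelled on that of Faltings and W\"ustholz \cite{FW}. The use of isogenies and semihomogeneous bundles to move stability conditions goes back to \cite{PolLI}. Our irrational bundles are relatives of the holomorphic bundles on noncommutative tori in \cite{PS}. Part~\ref{p3} adapts the classical argument which produces a finite-dimensional subrepresentation from a compact intertwiner.

\subsection{Further directions}
We do not describe the component of the stability manifold containing $\sigma$, or construct moduli spaces. We also leave open the case of general K\"ahler manifolds, where we know no replacement for the irrational Poincar\'e bundle.

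\part{Stability conditions with von Neumann coefficients}\label{p1}

\section{Continuous stability conditions}
All categories and functors are $\C$-linear and dg enhanced. We write $\lesssim$ for an inequality up to a constant independent of the objects. The phase of $re^{i\pi\phi}$ is $\phi$.

\subsection{Coefficients in a factor}\label{s:coeff}
A \emph{factor} means $\C$ or a $\mathrm{II}_1$ factor, with normalized trace $\tr$. An \emph{extension} is a unital trace-preserving inclusion. Countably many factors have a common extension, their tensor product.

We use the following facts about the algebra $\cU=\cU(M)$ of operators affiliated with a factor $M$; see \cite[Chapter 8]{Lue} and \cite{Ber}. It is von Neumann regular, self-injective on both sides, and the Ore localization of $M$. It contains $L^2M$. Its modules have a dimension in $[0,\infty]$ which is additive in short exact sequences, continuous under directed unions, and preserved by extensions. Finitely generated projective modules are classified by their dimension.

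Let $Y$ be a smooth projective variety and $G$ a generator of $D^b(Y)$. Let $\cD=\cD(Y;M)$ be the category of compact objects in the derived category of quasi-coherent $\cO_Y\otimes\cU$-modules, or equivalently of dg modules over $R\End(G)\otimes\cU$. Put
\[
\rho(F)=\dim\Ext^*(G,F).
\]
For $P\in\cD(Y;M_1)$ and $Q\in\cD(Y;M_2)$ define
\[
\hom^k(P,Q)=H^k(Y,P^\vee\otimes Q),\qquad \hom=\hom^0,
\]
where the tensor product is given coefficients in $\cU(M_1^{\rm op}\vo M_2)$. These are finitely generated projective modules.

The diagonal is a summand of a finite iterated extension of shifts of $G^\vee\boxtimes G$. So every $F$ is a summand of an iterated extension of a fixed number of shifts of $G\otimes R\Hom(G,F)$. This has three consequences. First, $F$ is compact if and only if $\Ext^*(G,F)$ is finitely generated projective. Second, $\dim\hom^*(P,Q)\lesssim\rho(P)\rho(Q)$. Third, a non-negative shift-invariant function on $\cD$ which is additive on sums and subadditive on triangles is $\lesssim\rho$. In particular $\rho(\Theta F)\lesssim\rho(F)$ for every exact functor $\Theta$.

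\begin{lemma}\label{limit}
Let $F_1\to F_2\to\cdots$ be a sequence in $\cD$ with $\sum_j\rho(\cone(F_j\to F_{j+1}))<\infty$, and with $\Ext^*(G,F_j)$ in a fixed finite range of degrees. There are $F\in\cD$ and compatible maps $F_j\to F$ with $\rho(\cone(F_j\to F))\to0$. Every compatible family $F_j\to Q\in\cD$ extends to $F$.
\end{lemma}
\begin{proof}
The duality $(-)^*=\Hom_\cU(-,\cU)$ is exact and kills modules of dimension zero. A module $K$ of finite dimension contains a countable direct sum of finitely generated projectives with quotient of dimension zero. Hence $K^{**}$ is finitely generated projective, and $K\to K^{**}$ has kernel and cokernel of dimension zero. The cohomology of $\mathrm{hocolim}\,F_j$ has finite dimension, so we can take $F=(\mathrm{hocolim}\,F_j)^{**}$. The last claim holds because $Q=Q^{**}$.
\end{proof}

\subsection{Phases}
\begin{defn}
A \emph{continuous stability condition} on $\cD$ consists of a homomorphism $Z\colon K_0(\cD)\to\C$ and bounded t-structures $(\cD_{>\phi},\cD_{\le\phi})$, $\phi\in\R$, with $\cD_{>\phi}$ decreasing and $\cD_{>\phi+1}=\cD_{>\phi}[1]$. Writing $\cD(a,b]=\cD_{>a}\cap\cD_{\le b}$, we require:
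\begin{enumerate}
\item[(S1)] if $0\ne F\in\cD(\phi,\phi+1]$, then $Z(F)$ is nonzero with phase in $(\phi,\phi+1]$;
\item[(S2)] $\rho(F)\lesssim|Z(F)|$ for $F\in\cD(\phi,\phi+\frac12]$, uniformly in $\phi$.
\end{enumerate}
\end{defn}
We denote the truncations by $\tau_{>\phi}$ and $\tau_{\le\phi}$. Put $\phi^+(F)=\inf\{\phi: F\in\cD_{\le\phi}\}$ and $\phi^-(F)=\sup\{\phi:F\in\cD_{>\phi}\}$. We say that $F$ has \emph{phases in $[a,b]$} if $\phi^-(F)\ge a$ and $\phi^+(F)\le b$, and is \emph{semistable} if $\phi^-(F)=\phi^+(F)$. By (S1), $\phi^+(F)\le\phi$ implies $F\in\cD_{\le\phi}$. Multiplying $Z$ by $e^{i\pi a}$ and adding $a$ to all phases is called \emph{rotating}. Define
\[
e_\psi(F)=\im\big(e^{-i\pi\psi}Z(\tau_{\le\psi+1}\tau_{>\psi}F)\big),\qquad m(F)=\sum_{k\in\Z}e_{k/2}(F).
\]

\begin{lemma}\label{basic}
\begin{enumerate}
\item The function $m$ is additive on truncation triangles, $|Z|\le m$, and $m\lesssim\rho\lesssim m$.
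\item For fixed $P$ we have $\Hom(P,\cD_{>\phi})=0$ when $\phi\gg0$.
\item If $F$ is joined to objects with phases in $[a,b]$ by morphisms whose cones have $\rho\to0$, then $F$ has phases in $[a,b]$.
\item If $P\in\cD_{>\phi}$, then $\rho(\tau_{\le\phi+\e}P)\to0$ as $\e\to0^+$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Each $e_\psi$ is additive and non-negative on the heart $\cD(\psi,\psi+1]$. Long exact sequences show that $m$ is subadditive on triangles and additive on truncation triangles. On $\cD(\frac k2,\frac{k+1}2]$ it equals $|\re Z|+|\im Z|$. Now use (S2) and Section~\ref{s:coeff}.

(2) It suffices to treat $P=G\otimes\cU$, where this follows from Serre duality. It also follows that objects with phases in a fixed interval have $\Ext^*(G,-)$ in a fixed finite range of degrees.

(3) Along a morphism, $e_\psi$ changes by at most a constant times $\rho$ of the cone. An object has phases in $[a,b]$ exactly when $e_\psi$ vanishes on it for all $\psi\ge b$ and all $\psi\le a-1$.

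(4) By (1) and Lemma~\ref{limit}, the objects $Q_k=\tau_{\le\phi+1/k}P$ have a limit $Q$. By (3), $Q\in\cD_{\le\phi}$. So the maps $Q_k\to Q$ are zero, and $\rho(Q_k)\to0$.
\end{proof}

A functor $\Theta$ has \emph{amplitude} $[a,b]$ if $\phi^-(\Theta F)\ge\phi^-(F)+a$ and $\phi^+(\Theta F)\le\phi^+(F)+b$ for all $F$. By Lemma~\ref{basic}(4), this is equivalent to $\Theta\cD_{>\phi}\subset\cD_{>\phi+a}$ and $\Theta\cD_{\le\phi}\subset\cD_{\le\phi+b}$ for all $\phi$. Thus a functor has lower bound $a$ exactly when its right adjoint has upper bound $-a$.

\begin{lemma}\label{compare}
Let $\Theta,\Theta'$ be endofunctors of $\cD$.
\begin{enumerate}
\item If $\Theta$ is an equivalence of amplitude $[-1,1]$ preserving $Z$, then it has amplitude $[0,0]$.
\item Suppose $\Theta'$ has amplitude $[0,1]$ and $\Theta'\Theta$ has amplitude $[0,0]$. Let $0<\delta<\frac12$. Suppose that $Z(\Theta'Q)/Z(Q)$ is nonzero with phase in $[-\delta,\delta]$ whenever $Q\ne0$ has phases in a sufficiently short interval. Then $\phi^-(\Theta F)\ge\phi^-(F)-\delta$ for all $F$.
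\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $F\in\cD_{\le\phi}$ and $T=\tau_{>\phi}\Theta F\in\cD(\phi,\phi+1]$. Then $\Theta^{-1}T$ is an extension of $F$ and $\Theta^{-1}(\tau_{\le\phi}\Theta F)[-1]$, so it lies in $\cD(\phi-1,\phi]$. It has the same central charge as $T$, so $T=0$. The same applies to $\Theta^{-1}$.

(2) Suppose $\psi=\phi^-(\Theta F)<\phi^-(F)-\delta$, and let $Q=\tau_{\le\psi+\e}\Theta F\neq0$. The object $\Theta'Q$ is an extension of $\Theta'\Theta F$ and $\Theta'(\tau_{>\psi+\e}\Theta F)[1]$. For small $\e$ it therefore lies in $\cD(\psi+\delta+\e,\psi+1+\e]$. This contradicts the assumption on $Z(\Theta'Q)$.
\end{proof}

\section{Products with the projective line}
Let $\cD_i=\cD(Y_i;M_i)$, $i=1,2$, carry continuous stability conditions. A \emph{pairing} $H^*(P,Q)$, for $P\in\cD_1$ and $Q\in\cD_2$, is one of
\[
\Ext^*(\Theta P,Q),\qquad\Ext^*(P,\Theta Q),\qquad\hom^*(P,Q),
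\]
where $\Theta$ is a functor, and $Y_1=Y_2$ in the last case. It is \emph{orthogonal} if $H^0(\cD_{1,>\phi},\cD_{2,\le\phi})=0$ for all $\phi$. A pairing induces one of the same kind after $Y_1$ and $Y_2$ are multiplied by a common variety.

Let $p\colon Y\times\PP^1\to Y$ be the projection. For $F$ on $Y\times\PP^1$ put $F^0=p_*F(-1)$ and $F^1=p_*F$. This section proves the following.

\begin{prop}\label{P1}
To a continuous stability condition $\sigma$ on $\cD(Y;M)$ and $t>0$ one can attach a continuous stability condition $\sigma_t$ on $\cD(Y\times\PP^1;M)$, compatibly with rotation, with central charge
\[
Z_t(F)=(\tfrac12+it)Z(F^0)+(\tfrac12-it)Z(F^1).
\]
\begin{enumerate}
\item Orthogonal pairings induce orthogonal pairings. Hence the amplitude of a functor is inherited by its product with $\PP^1$.
\item There is a value of $t$, independent of $\sigma$, for which $-\otimes\cO(-1)$ has amplitude $[-\frac14,0]$.
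\end{enumerate}
\end{prop}

\subsection{Torsion pairs for triples}
Let $H$ be orthogonal and $\cA_i=\cD_i(-\frac12,\frac12]$. Write $Z=\ell+id$, so that $\ell\ge0$ on $\cA_i$. A \emph{triple} consists of $P\in\cA_1$, $Q\in\cA_2$ and $f\in H^0(P,Q)$. Since $H^0$ is left exact in each variable, triples form an abelian category with termwise kernels and cokernels. A subtriple is a pair of subobjects $(P',Q')$ such that $f$ vanishes in $H^0(P',Q/Q')$. In particular $(\tau_{>\phi}P,\tau_{>\phi}Q)$ is a subtriple. We extend $\ell$ and $\rho$ to triples by summing.

\begin{lemma}\label{triples}
\begin{enumerate}
\item Suppose $\phi^+(Q)<\frac12$, and $f$ vanishes in $H^0(P',Q/Q')$ for subobjects with $\rho(P/P')+\rho(Q')$ arbitrarily small. Then $f=0$.
\item Let $y=(a_1d+b_1\ell)(P)+(a_2d+b_2\ell)(Q)$ with $a_1,a_2>0$. Let $\cT$ consist of the triples whose nonzero quotients all have $y>0$, and $\cF$ of those whose subtriples all have $y\le0$. Then $(\cT,\cF)$ is a torsion pair.
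\end{enumerate}
\end{lemma}
\begin{proof}
(1) For the pairing $\hom$, the class $f$ generates a submodule of dimension zero in a projective module, so it vanishes. In the other two cases, orthogonality shows that $f$ is determined by the map it induces on zeroth cohomology. The image $I$ of this map has $\ell(I)\lesssim\rho(P/P')+\rho(Q')$ and $\phi^+(I)<\frac12$. So $I=0$.

(2) Choose $\gamma<\frac12$ so close to $\frac12$ that $y>0$ on nonzero triples with phases $\ge\gamma$, and $y<0$ on those with phases $\le-\gamma$. It suffices to decompose a triple $R$ with phases in $[-\gamma,\gamma]$. For this we find a smallest subtriple maximizing $y$.

Call $A\subset R$ \emph{strict} if $A$ and $R/A$ have phases in $[-\gamma,\gamma]$. Any $A$ can be made strict without decreasing $y$: replace it by $\tau_{>-\gamma}A$, and then by the preimage of $\tau_{>\gamma}(R/A)$. For strict $A\subset A'$ we have $\rho(A'/A)\lesssim\ell(A')-\ell(A)$. In particular $y$ has a finite supremum $y_0$.

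Apply Lemmas~\ref{limit} and~\ref{basic}(3) termwise to an increasing sequence of strict subtriples, or to the quotients by a decreasing sequence. In both cases the sequence converges to a strict pair of subobjects, which is a subtriple by (1). The functions $y$ and $\ell$ pass to the limit. In the increasing case the limit is the least strict upper bound.

For strict $A,A'$ let $A\vee A'$ be the least strict subtriple containing both. Then
\[
y(A\vee A')\ge y(A+A')\ge y(A)+y(A')-y_0.
\]
Choose strict $A_j$ with $y(A_j)\ge y_0-2^{-j}$. The decreasing sequence $\bigvee_{j\ge k}A_j$ converges to a maximizer. Maximizers are strict and closed under intersection. A further decreasing limit gives one with minimal $\ell$, and this is the smallest.
\end{proof}

\subsection{The construction}
By Beilinson's resolution, $F\mapsto(F^0\rightrightarrows F^1)$ identifies $\cD(Y\times\PP^1;M)$ with Kronecker diagrams in $\cD(Y;M)$. Termwise truncation defines a continuous stability condition $\sigma_0$ with central charge $Z_0$. We mark its subcategories and truncations with a superscript $0$.

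Let $\alpha\in(0,\frac12)$ be the phase of $\frac12+it$, and fix $\e>0$ with $\alpha+\e<\frac12$. For $0\ne F\in\cD^0(s,s+\e]$, the number $Z_t(F)$ has phase in $(s-\alpha,s+\e+\alpha]$, and $\rho(F)\lesssim|Z_t(F)|$.

The heart $\cD^0(\psi-\frac12,\psi+\frac12]$ is, after rotation, the category of triples for $\Ext^*(P,Q^{\oplus2})$. Lemma~\ref{triples} applied to $\im(e^{-i\pi\psi}Z_t)$ gives a torsion pair $(\cT_\psi,\cF_\psi)$. Define $\sigma_t$ by tilting:
\[
\cD_{>\psi}=\langle\cD^0_{>\psi+1/2},\cT_\psi\rangle,\qquad\cD_{\le\psi}=\langle\cF_\psi,\cD^0_{\le\psi-1/2}\rangle .
\]
Then $\cD^0_{>\psi+\alpha}\subset\cD_{>\psi}\subset\cD^0_{>\psi-\alpha}$.

\begin{lemma}
The family $\sigma_t$ is a continuous stability condition.
\end{lemma}
\begin{proof}
Let $F\in\cF_\psi\cap\cD^0_{>s}$ with $s\ge\psi-\alpha-\e$. We claim that $Z_t(F)$ lies in the sector of phases $[s-\alpha,\psi]$ and that $\rho(F)\lesssim|Z_t(F)|$. For $s\ge\psi+\alpha$ we have $F=0$, and we decrease $s$ in steps of $\e$. The claim holds for $\tau^0_{>s+\e}F\in\cF_\psi$. Its charge and that of $\tau^0_{\le s+\e}F$ both lie in the sector $[s-\alpha,s+\e+\alpha]$, which has width less than $1$. This gives the estimate. The phase is at most $\psi$ because $F\in\cF_\psi$.

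Now let $\psi<\psi'\le\psi+\e$ and $F\in\cD_{\le\psi}$. Since $(\tau_{\le\psi'}F)[-1]\in\cD_{\le\psi}$, the object $T=\tau_{>\psi'}F$ lies in $\cF_\psi\cap\cT_{\psi'}$. The claim forces $T=0$. So the t-structures are monotone.

Finally, $\cD(\psi-\e,\psi]=\cT_{\psi-\e}\cap\cF_\psi$. By the claim, its nonzero objects have charge of phase in $(\psi-\e,\psi]$ and satisfy $\rho\lesssim|Z_t|$. Subdividing intervals gives (S1) and (S2).
\end{proof}

\subsection{Functoriality}\label{s:funct}
\begin{proof}[Proof of Proposition~\ref{P1}(1)]
The induced pairing fits into long exact sequences
\[
H^{k-1}(P^0,Q^1)^{\oplus2}\to H^k(P,Q)\to H^k(P^0,Q^0)\oplus H^k(P^1,Q^1)\to H^k(P^0,Q^1)^{\oplus2},
\]
so it is orthogonal for $\sigma_0$. Let $P\in\cD_{>0}$, $Q\in\cD_{\le0}$ and $f\in H^0(P,Q)$. We show that $f=0$.

We may replace $P$ by $\tau^0_{\le\alpha}P$ and $Q$ by $\tau^0_{>-\alpha}Q$. By Lemmas~\ref{basic}(4) and~\ref{triples}(1), it suffices to show that $f$ vanishes on $\tau_{>\eta}P$ for small $\eta>0$. After rotating, we may thus assume that $P\in\cD_{>0}$, $Q\in\cD_{\le-\eta}$, and that their $\sigma_0$-phases lie in a compact subset of $(-\frac12,\frac12)$. Put
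\[
y(F)=2\im Z_t(F)=(d+2t\ell)(F^0)+(d-2t\ell)(F^1).
\]
Then $y>0$ on nonzero quotients of $P$. For some $c>0$, the function $y'=y+c\ell$ satisfies $y'\le-c\ell$ on subobjects of $Q$. The class $f$ amounts to two triples $R^v=(P^v,Q^v,f^v)$ and two morphisms $R^0\rightrightarrows R^1$.

\emph{Step 1: a filtration.} Fix a small $\e>0$. For $\lambda>0$, let $(\cT^\lambda,\cF^\lambda)$ be the torsion pair on triples $(A,A',g)$ defined by
\[
(\ell+\e d)(A)-\lambda(\ell-\e d)(A').
\]
On $\cF^{\lambda}$ we have $(\ell-\e d)(A')\ge0$, because $(0,A')$ is a subtriple. So $\cF^\lambda$ grows with $\lambda$. Put $\lambda_j=(1+\e^2)^{-j}$ for $j\in\Z$. Torsion parts are functorial. Hence the $\cT^{\lambda_j}$-parts of $R^0$ and $R^1$ form subdiagrams $P_j\subset P$ and $Q_j\subset Q$, increasing with $j$.

\emph{Step 2: the graded pieces.} Call $\tan\pi\phi$ the slope of the phase $\phi$, and write $A_{>s}$, $A_{\le s}$ for truncation at slope $s$. For objects with bounded slopes, Riemann sums give
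\begin{equation}\label{cake}
(d+b\ell)(A)=\int_{-b}^\infty\ell(A_{>s})\,ds-\int_{-\infty}^{-b}\ell(A_{\le s})\,ds.
\end{equation}
We test the definitions of $\cF^\lambda$ and $\cT^\lambda$ on truncations. A triple in $\cF^\lambda$ has slopes $\le1/\e$, one in $\cT^\lambda$ has slopes $\ge-1/\e$, and respectively
\begin{equation}\label{dom}
\ell(A_{>s})\le\lambda\ell(A'_{>s})\quad(s\ge0),\qquad\qquad\ell(A_{\le s})\ge\lambda\ell(A'_{\le s})\quad(s\le0).
\end{equation}
For $|s|\le2t$ the same inequalities hold up to the factor $(1+2t\e)/(1-2t\e)$. By \eqref{cake}, a triple in $\cF^{\lambda_j}\cap\cT^{\lambda_{j+1}}$ therefore satisfies
\[
(d\pm2t\ell)(A)\le\lambda_j(d\pm2t\ell+C\e\ell)(A'),
\]
with $C$ depending only on $t$. Take $C\e\le c$, and put $a_j=y(P/P_j)\ge0$ and $b_j=y'(Q_j)\le-c\ell(Q_j)$. We obtain
\begin{equation}\label{abel}
a_j-a_{j+1}\le\lambda_j(b_{j+1}-b_j).
\end{equation}
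Also \eqref{cake} and \eqref{dom} give $a_j=O(\lambda_j)$ and $b_j=O(\lambda_j^{-1})$.

\emph{Step 3: summation.} Summing \eqref{abel} over $j\ge0$ gives
\[
a_0\le-b_0+\sum_{j\ge1}(\lambda_{j-1}-\lambda_j)b_j\le-b_0-c\ell(Q_0).
\]
Dividing \eqref{abel} by $\lambda_j$ and summing over $j<0$ gives $b_0\ge-a_0$. Hence $\ell(Q_0)=0$, so $Q_0=0$. Then $a_0=0$, so $P_0=P$. Thus $(P^v,0)$ is a subtriple of $R^v$, which means $f=0$.

The assertion on amplitudes follows by rotating and using the first two kinds of pairing.
\end{proof}

Give $\cD(\mathrm{pt};M)$ the stability condition with $Z=\dim$ and modules of phase $0$. For $M=\C$ our construction gives slope stability on $\PP^1$. Points have phase $0$, and $\cO(k)$ has the phase $\theta_k\in(-1,0)$ of $k+\frac12-it$. Now apply part (1) to the functors $A\otimes-\colon\cD(\mathrm{pt};\C)\to\cD(Y;M)$. We obtain:
\begin{equation}\label{box}
\text{if $S$ is semistable of phase $\theta$, then $-\boxtimes S$ has amplitude $[\theta,\theta]$.}
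\end{equation}

\begin{proof}[Proof of Proposition~\ref{P1}(2)]
Restriction to $Y\times\{x\}$ is left adjoint to $-\boxtimes\cO_x$, and its shift by $-1$ is right adjoint. So $-\otimes\cO_x$ has amplitude $[0,1]$. Hence so does $-\otimes\cO(1)$, and $-\otimes\cO(-1)$ has amplitude $[-1,0]$.

In the same way $F\mapsto p_*F(-k)$ has amplitude $[-1-\theta_{k-2},-\theta_k]$. This lies in the open interval $(-1-\theta_{k-1},-\theta_{k-1})$. Put $v=Z(F^1)-Z(F^0)$ and $w_k=k-\frac12-it$. Then $w_k$ has phase $\theta_{k-1}$, and $Z(p_*F(-k))=Z_t(F)-w_kv$. If $F\neq0$ has phases in a short enough interval, we conclude that $w_k(1-w_kv/Z_t(F))$ lies in the closed lower half-plane. That is,
\[
\im\big(w_k^2v/Z_t(F)\big)\ge-t.
\]
Take $t$ a large integer and $k=0,\pm3t$. The numbers $w_k^2/t^2$ are close to $-1$ and $8\mp6i$, whose convex hull has $0$ in its interior. So $|v|\le C|Z_t(F)|/t$ for an absolute constant $C$. Since $Z_t(F(1))=Z_t(F)+v$, Lemma~\ref{compare}(2) applies with $\delta=\frac14$.
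\end{proof}

\section{Powers of an elliptic curve}
From now on $E=\C/\Z[i]$ and $Y=E^n$. Let $\FM$ denote the Fourier--Mukai transform of a torus given by its Poincar\'e bundle. On any power of $E$, let $L$ be the external product of copies of a fixed line bundle of degree $3$.

\begin{prop}\label{Y}
There are a K\"ahler class $\omega_Y$, a class $\zeta\in K_0(Y)\otimes\C$ with $\ch\zeta=e^{-i\omega_Y}$, and continuous stability conditions on all $\cD(Y;M)$ with $Z(F)=\chi(\zeta\otimes F)$, such that:
\begin{enumerate}
\item extension of coefficients preserves $\phi^\pm$, and the pairing $\hom$ is orthogonal;
\item $\cO_Y$ is semistable;
\item for fixed $j\neq0$ and $V=[m]_*L^j$, the amplitudes of $V\otimes-$ and $\FM^{-1}(V\otimes\FM(-))$ shrink to $[0,0]$ as $m\to\infty$, uniformly in $M$.
\end{enumerate}
\end{prop}

Embed $E$ in $\PP^1\times\PP^1$ with bidegree $(2,2)$, and write $\iota$ for the product of this embedding with a variety $Y'$. Given a continuous stability condition on $\cD(Y';M)$, apply Proposition~\ref{P1} twice, with $t$ as in part (2).

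\begin{lemma}\label{restrict}
The preimages of $\cD_{>\phi}$ and $\cD_{\le\phi}$ under $\iota_*$ define a continuous stability condition on $\cD(Y'\times E;M)$ with central charge $Z\circ\iota_*$. This construction preserves orthogonality of pairings.
\end{lemma}
\begin{proof}
We follow \cite[Theorem 2.1.2]{Pol}. By Proposition~\ref{P1}, $-\otimes\cO(-2,-2)$ has amplitude $[-1,0]$. So $\iota_*\iota^*$ preserves $\cD_{>\phi}$. Put $F_0=F$ and $F_{j+1}=\cone(\iota^*\tau_{>\phi}\iota_*F_j\to F_j)$. The map $\iota_*F_j\to\iota_*F_{j+1}$ kills $\tau_{>\phi}$ and induces an isomorphism on $\tau_{\le\phi}$. Hence $F_\infty=\mathrm{hocolim}\,F_j$ satisfies $\iota_*F_\infty=\tau_{\le\phi}\iota_*F$. It follows that $F_\infty$ is compact, and $F\to F_\infty$ gives the truncation triangle.

If $\iota_*F\in\cD_{>\phi}$, then $F\to F_j$ vanishes for some $j$. So $F$ is a summand of an iterated extension of objects $\iota^*P$ with $P\in\cD_{>\phi}$. Adjunction now gives orthogonality, for $\Hom$ and for every induced pairing. Conditions (S1) and (S2) are inherited, since $\iota^*$ takes generators to generators.
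\end{proof}

\begin{proof}[Proof of Proposition~\ref{Y}]
Start from a point and apply Lemma~\ref{restrict} $n$ times. For $Y'=\mathrm{pt}$ and $M=\C$ the central charge is $\deg-(2+4it)\,\mathrm{rk}$. At each step we twist by a line bundle of degree two to remove the real part of this coefficient. This gives the stated central charge.

Part (1) holds on a point and is inherited. Line bundles and skyscraper sheaves on $E$ are semistable by \cite[Section 9]{Bri}. As before, \eqref{box} holds for them. This gives (2).

Amplitudes are inherited, so in (3) it suffices to treat $V=[m]_*L^{\pm j}$, $j>0$, on the last factor. As in the previous proof, $-\otimes\cO_x$ and $-\otimes\cO(x)$ have amplitude $[0,1]$. So $-\otimes P$ has amplitude $[-1,1]$ for $P\in\mathrm{Pic}^0(E)$. It preserves $Z$, because $P\mapsto Z(F\otimes P)-Z(F)$ is a bounded homomorphism to $\C$. By Lemma~\ref{compare}(1) it has amplitude $[0,0]$.

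The bundle $V=[m]_*L^j$ contains $[m]_*\cO$, a sum of $m^2$ line bundles of degree zero, with quotient of length $3j$. So $V\otimes-$ has amplitude $[0,1]$, and $Z(V\otimes Q)=m^2Z(Q)+3jZ(\cO_0\otimes Q)$. Moreover $V\otimes V^\vee$ is a sum of line bundles of degree zero. Lemma~\ref{compare}(2) and adjunction show that the amplitudes of $V^\vee\otimes-$ and $V\otimes-$ shrink to $[0,0]$.

This argument used \eqref{box} only for skyscraper sheaves. These are the Fourier transforms of shifted line bundles, so it also applies to the stability condition transported by $\FM$ on the last factor. Finally, a failure of uniformity would involve countably many factors, and would persist in a common extension by (1).
\end{proof}

\part{Fourier--Mukai transforms between arbitrary tori}\label{p2}

\section{Cohesive modules with coefficients}

\subsection{The categories}\label{s:coh}
Let $S$ be a complex torus and $M$ a finite von Neumann algebra. A \emph{cohesive module} \cite{Blo} over $M$ is a bounded graded smooth bundle of finitely generated projective $M$-modules, with a flat antiholomorphic superconnection. Let $\cC(S;M)$ be their homotopy category. Extension of coefficients is written $F\mapsto F_M$ and is often suppressed.

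We use two results of \cite{Blo}. The first is that $\cC(S;\C)=D^b(S)$. The second is a finiteness criterion. Suppose that a module with flat superconnection, possibly of infinite rank, has identity homotopic to a finite-rank map with respect to the part of the superconnection of form degree zero. Then it is equivalent to a cohesive module.

Pullbacks, duals and tensor products are defined termwise. A dual has coefficients in $M^{\rm op}$, and a tensor product in $M\vo N$. The direct image along a projection of tori is the fibrewise Dolbeault complex, and it is again cohesive up to equivalence. Indeed, suppose first that the terms are free. The fibrewise $\bar\partial$ contracts onto the Fourier modes of frequency at most $R$ by a homotopy of norm $O(1/R)$, so the perturbation lemma applies for large $R$. A general $F$ is a summand of a module with free terms, obtained by adding $F[1]$ and a contractible module, and the finiteness criterion passes to summands. The same contraction works with coefficients in $L^2M$. Base change, the projection formula and Serre duality follow on Dolbeault complexes as usual.

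Thus a kernel over $N$ defines functors $\cC(S;M)\to\cC(S';M\vo N)$. We identify functors with their kernels. \emph{In a composite, each kernel contributes its own tensor factor to the coefficients.} We define $\hom$ on any torus by the formula of Section~\ref{s:coeff}.

On $Y$, the resolution of the diagonal embeds $\cC(Y;M)$ as a dense subcategory of the perfect $R\End(G)\otimes M$-modules. As $\cU$ is an Ore localization, \cite[Theorem 2.1]{Nee} shows that $\cD(Y;M)$ is the idempotent completion of a Verdier quotient of $\cC(Y;M)$. So if $F\in\cC(Y;M)$, every map $P\to F$ in $\cD(Y;M)$ lifts to $\cC(Y;M)$ after $P$ is replaced by $P\oplus P[1]$. Kernels on $Y\times Y$ act compatibly on both categories. Phases of objects of $\cC(Y;M)$ are taken in $\cD(Y;M)$.

\subsection{Semihomogeneous bundles}
Write $S=V/\Gamma$, and identify constant real $(1,1)$-forms with Hermitian forms on $V$. A nonzero Hermitian holomorphic bundle of $M$-modules is \emph{semihomogeneous of slope $\mu$} if its curvature is the scalar $-2\pi i\mu$. Its pullback to $V$ is then $L_\mu\otimes W_0$. Here $L_\mu$ is the line bundle of slope $\mu$ on $V$, and $W_0$ is a fixed module with a projective unitary action of $\Gamma$. Every $\mu$ occurs over some factor: take the twisted group von Neumann algebra of $\Gamma$ and embed it in a factor.

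\begin{lemma}\label{push}
Let $W$ be semihomogeneous on $S_1\times S_2$, with slope $\mu$ nondegenerate of index $k$ on $V_2$. Its direct image on $S_1$ is a semihomogeneous bundle in degree $k$. The slope is the critical value of $\mu(v_1,v_2)$ in $v_2$.
\end{lemma}
\begin{proof}
The $\mu$-orthogonal splitting $V_2^\perp\oplus V_2$ writes the pullback of $W$ to $V_1\times S_2$ as $L_{\mu'}\boxtimes W|_{S_2}$, where $\mu'$ is the critical value. The curvature is scalar, so the Bochner estimates for a nondegenerate line bundle apply unchanged. They show that the Dolbeault complex of $W|_{S_2}$ is equivalent to a projective module in degree $k$. It is nonzero by the $L^2$-index theorem \cite{Sch}, and $\Gamma_1$ acts unitarily.
\end{proof}

Fix a positive form $h$ on $V$.

\begin{lemma}\label{vanish}
\begin{enumerate}
\item If $W,W'$ are semihomogeneous over $M$ with slopes $\mu<\mu'$, then $\Hom(W,W'[j])=0$ for $j>0$.
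\item Let $F\in\cC(S;M)$ have terms in degrees $\le0$. There is $k>0$ with the following property. If $W$ is semihomogeneous of slope $-kh$ over an extension of $M$, with fibres free of rank one, then some map $W^{\oplus a}\to F$ has cone equivalent to a module with terms in degrees $\le-1$.
\end{enumerate}
\end{lemma}
\begin{proof}
On forms of positive degree on $V$ with values in $L_{kh}$, the operator $K=\bar\partial^*\Box^{-1}$ satisfies $[\bar\partial,K]=1$. It commutes with the unitary lifts of translations. By Mehler's formula and scaling, its kernel is integrable, with $L^1$-norm $O(k^{-1/2})$. So $K$ acts with that norm on bounded $\Gamma$-equivariant forms with values in any Banach space. Taking $kh=\mu'-\mu$ and the Banach space $\Hom_M(W_0,W'_0)$ proves (1).

For (2), write $F$ as the image of a smooth projection $e$ in a trivial bundle. The differential of $\Hom^\bullet(W,F)$ is $D=e\bar\partial+A$, with $A$ of order zero and independent of $W$. In positive total degree all components have positive form degree. There $[D,eK]=1-R$, where $R$ has order $-1$ and sup-norm $O(k^{-1/2})$. For large $k$ the operator $1-R$ is invertible, also on smooth forms by elliptic regularity. So $\Hom(W,F[j])=0$ for $j>0$.

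Apply this to $F\otimes I_x$, using the translates of one model in degrees $\le0$ for the ideal sheaf of a point. The bound on $k$ is uniform in $x$. Hence $\Hom(W,F)$ surjects onto $H^0(F_x)$ for every $x$. By compactness of $S$, finitely many maps make $W^{\oplus a}\oplus F^{-1}\to F^0$ surjective everywhere. This map splits smoothly, so $F^0$ can be cancelled from the cone.
\end{proof}

\section{Resolutions of the identity}
Let $X,B,\omega$ be as in Theorem~\ref{main}, with $n=\dim X$. Identify the universal covers of $(X,\omega)$ and $(Y,\omega_Y)$ with the standard Hermitian space $\C^n$. On $X\times Y$ put
\[
\Omega(x,y)=-B(x)+2\re\langle x,y\rangle .
\]
The letter $\Phi$ denotes any functor from $X$ to $Y$ whose kernel is semihomogeneous of slope $\Omega$ over a factor. The letter $\Psi$ denotes any functor from $Y$ to $X$ with kernel $W[n]$, where $W$ is semihomogeneous of slope $-\Omega$ over a factor. If $\Phi$ has kernel $W^\vee$, Serre duality gives
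\begin{equation}\label{adj}
\hom(\Psi P,F)=\hom(P,\Phi F),\qquad\hom(F,\Psi P)=\hom(\Phi F,P).
\end{equation}

For $U$ on $S\times\hat S$, let $g_U$ be the transform with kernel $U$ tensored with the Poincar\'e bundle, followed by $\FM^{-1}$. Thus $g_\cO$ is the identity of $S$. If $U$ is semihomogeneous of slope $\mu$, we call $g_U$ a \emph{perturbation of slope $\mu$}.

A \emph{resolution} of $K$ by $K_0,\dots,K_r$ is an object $\tilde K$ which has $K$ as a summand and is filtered with successive quotients $K_0,K_1[1],\dots,K_r[r]$. It comes with a map $K_0\to\tilde K\to K$.

\begin{prop}\label{res}
\begin{enumerate}
\item Every perturbation of slope $0$ on $Y$ has amplitude $[0,0]$. So does every $\Phi\Psi$.
\item For $\e>0$, the identity of $Y$ has a resolution by kernels $g_k$ over $\C$ of amplitude $[-\e,\e]$ on all $\cD(Y;M)$. The kernels $g_0\Phi$ are semihomogeneous of a slope $\Omega'<\Omega$.
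\item For $\Omega'<\Omega$, the identity of $X$ has a resolution by kernels $J_k$ over some factor. Each $J_k$ is a finite sum of kernels $\Psi g\Phi$ with extended coefficients. All $\Phi'J_k$ are semihomogeneous of slope $>\Omega'$.
\end{enumerate}
\end{prop}

\begin{lemma}\label{compose}
Let $g$ be a perturbation of sufficiently small slope $\mu$.
\begin{enumerate}
\item If $g$ is on $Y$, then $g\Phi$ is semihomogeneous of slope $\Omega+\mu\circ I+O(|\mu|^2)$, for a fixed linear isomorphism $I$.
\item If $g$ is on $X$, then $\Phi g$ is semihomogeneous of slope $\Omega+O(|\mu|)$, and $\Psi\Phi g\Psi\Phi$ is a perturbation of slope exactly $\mu$.
\end{enumerate}
Moreover $\Phi\Psi$ is a perturbation of slope $0$.
\end{lemma}
\begin{proof}
For the claims about perturbations, first compose with $\FM$. Each kernel in question is then a direct image of a semihomogeneous bundle, and we apply Lemma~\ref{push}.

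In each of $\FM^{-1}\FM$, $\Phi\Psi$ and $\Psi\Phi$, the middle variable enters only through a perfect pairing with the difference of its two neighbours. So the slope is nondegenerate of index $n$ in the middle variable and one neighbour, which cancels the shift $[n]$. Taking the critical value sets the neighbours equal, and so has the effect of deleting the two functors. This gives all the claims for $\mu=0$, and the exact slope in (2).

Nondegeneracy persists for small $\mu$. To first order, the critical value changes by the value of $\mu$ at the old critical point. In (1) this point is $(y,\pm x)$, where $x$ is viewed as a vector in the universal cover of $\hat Y$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{res}]
(1) Fix a resolution of the diagonal of $Y\times\hat Y$ by sums of copies of $L^{-c_k}\boxtimes L^{-c_k}$, and take $c>\max c_k$, with all $c_k>0$. Let $U$ have slope $0$. Apply the resolution to $[m]^*U\otimes L^c$, twist by $L^{-c}$, and push forward by $[m]$. By Lemma~\ref{push}, $U$ has a resolution by the bundles $[m]_*L^{-c-c_k}$ tensored with projective modules. Letting $m\to\infty$ in Proposition~\ref{Y}(3) shows that $g_U$ has lower amplitude bound $0$. The dual of a resolution of $U^\vee$ gives the upper bound.

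(2) Take $U=\cO$ and $m$ large in this construction, and use Lemma~\ref{compose}(1).

(3) Work on $S=X\times\hat X$. Given $k>0$, Lemma~\ref{compose}(2) provides, for all large $m$, a bundle $U_m$ of slope $-kh/m^2$ over a factor $N_m$ such that $g_{U_m}$ has the form $\Psi g\Phi$. After tensoring $g$ with a projective module over a further factor, we may assume that the fibres of $U_m$ are free of rank one. The bundles $[m]^*U_m$ all have slope $-kh$. Together they form a single semihomogeneous bundle over $\prod_mN_m$.

Start with $\cO_S$ and apply Lemma~\ref{vanish}(2) $2n+1$ times, each time to a shift of the previous cone. At each step use a bundle of the kind just described, discard finitely many $m$, and tensor the $m$th coefficient algebra with $N_m$. The last cone lies in degrees $<-\dim S$, so it receives no nonzero map from $\cO_S$. We obtain a resolution of $\cO_S$ by bundles of slopes $-k_jh$.

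Take its $m$th component and push it forward by $[m]$. This resolves $\cO_S$ by sums of bundles $U_m\otimes P$ with $P\in\mathrm{Pic}^0(S)$, of slopes $-k_jh/m^2$. Twisting by $P$ composes $\Psi g\Phi$ with a flat twist on the right and a translation on the left, which preserves its form. The last assertion holds for large $m$ by Lemma~\ref{compose}(2).
\end{proof}

\part{Descent to coherent sheaves}\label{p3}

\section{Approximate truncations}
Fix $\cE\in D^b(X)$ and $\phi\in\R$. A \emph{cell} is an object $\Psi P$ with $\phi^-(P)>\phi$, possibly with extended coefficients. By Proposition~\ref{res}(1), every $\Phi$ takes cells to objects with $\phi^->\phi$.

\begin{prop}\label{approx}
There are a factor $M$, a sequence $0=T_0\to T_1\to\cdots$ in $\cC(X;M)$, and compatible maps $u_j\colon T_j\to\cE_M$ with cones $F_j$, such that:
\begin{enumerate}
\item each $T_j$ is an iterated extension of cells;
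\item for every $\Phi$, the systems $(\Phi T_j)_j$ and $(\tau_{>\phi+\e}\Phi\cE_M)_{\e\to0^+}$ are isomorphic as ind-objects over $\Phi\cE_M$;
\item let $o_{ji}\in\hom(T_j,F_i)$ be the image of $\mathrm{id}_\cE\otimes1\in\hom(\cE_M,\cE_M)$. There is $i$ such that, for all $j$, the module generated by $o_{ji}$ has dimension less than $\frac14$.
\end{enumerate}
\end{prop}

\begin{lemma}\label{kill}
Let $F\in\cC(X;M)$ and $0<\e<1$. Over an extension $M'$ of $M$ there is a map $F\to F'$ whose fibre is a sum of cells, with the following property. Let $\Phi'$ have coefficients $N'$, and let $P\to\Phi'F$ be a map in $\cD$ over an extension of $M'\vo N'$, with $\phi^-(P)>\phi+\e$. Then $P\to\Phi'F'$ factors through an object $P'$ with $\phi^-(P')\ge\phi^-(P)+\frac12$.
\end{lemma}
\begin{proof}
Choose $\tilde g$ by Proposition~\ref{res}(2) for $\e/4$, and then $\tilde J$ by Proposition~\ref{res}(3). Write $J_0=\bigoplus_s\Psi_sg'_s\Phi_s$. Lift $\tau_{>\phi+\e/2}(g'_s\Phi_sF)\to g'_s\Phi_sF$ to a map $P_s\to g'_s\Phi_sF$ as in Section~\ref{s:coh}. Let $F'$ be the cone of
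\[
\textstyle\bigoplus_s\Psi_sP_s\to J_0F\to F.
\]
By Lemma~\ref{vanish}(1), $\Hom(g_0\Phi',\Phi'J_k[k])=0$ for $k>0$. So the map of kernels $g_0\Phi'\to\Phi'$ factors through $\Phi'J_0$. Hence $g_0P\to P\to\Phi'F$ factors through $\Phi'J_0F$.

Now $\phi^-(g_0P)>\phi+\e/2$, and $\Phi'\Psi_s$ has amplitude $[0,0]$. So the map factors further through $\bigoplus\Phi'\Psi_sP_s$, and it vanishes in $\Phi'F'$. Therefore $P\to\tilde gP\to P\to\Phi'F'$ factors through $P'=\cone(g_0P\to\tilde gP)$. This is an iterated extension of the $g_kP[k]$ with $k\ge1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{approx}]
Start with $F_0=\cE$ and apply Lemma~\ref{kill} repeatedly, with $\e\to0$. Let $M$ be the factor generated by the increasing sequence of coefficients. Let $T_j$ be the fibre of $\cE_M\to F_j$, realized as an increasing sequence of cohesive modules. Then (1) holds.

By Lemmas~\ref{kill} and~\ref{basic}(2),
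\begin{equation}\label{dies}
\varinjlim\nolimits_j\Hom(P,\Phi F_j)=0\qquad\text{whenever }\phi^-(P)>\phi.
\end{equation}
Both systems in (2) consist of objects with $\phi^->\phi$, and on such objects both represent $\Hom(-,\Phi\cE_M)$. This proves (2).

We turn to (3). By \eqref{dies}, for $\psi>\phi$ and $l'\gg l$ the map $\Phi F_l\to\Phi F_{l'}$ factors through $\tau_{\le\psi}\Phi F_l$. By \eqref{adj} and Proposition~\ref{Y}(1), $\varinjlim_l\hom(-,F_l)$ therefore vanishes on cells, and so on every $T_j$. Hence the class of $u_j$ in $\hom(T_j,\cE_M)$ lifts to $\varinjlim_l\hom(T_j,T_l)$.

For a module-valued bifunctor $H$, put $H(j,i)=\varinjlim_lH(T_j,T_l/T_i)$. Call $H$ \emph{negligible} if, for all $i$ and $\delta>0$, there is $i'\ge i$ with the following property: for every $j$ there is $j'\ge j$ such that $H(j',i)\to H(j,i')$ has image of dimension less than $\delta$. The class $o_{ji'}$ lies in the image of $H(j',0)\to H(j,i')\to\hom(T_j,F_{i'})$ for $H=\hom$ and every $j'\geq j$. So it suffices to show that $\hom$ is negligible.

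Negligibility passes to summands and is unaffected by extension of coefficients. It also passes to the middle term of an exact sequence $H'\to H\to H''$. Indeed, for composable transition maps $f_1,f_2$, the rank of $H(f_2f_1)$ is at most the rank of $H''(f_1)$ plus that of $H'(f_2)$. By Proposition~\ref{res}(3) and \eqref{adj}, it remains to treat
\[
H(T,T')=\hom(\Phi'T,g\Phi T'[k]).
\]
Write $A_\e=\tau_{>\phi+\e}\Phi\cE_M$, and define $A'_\e$ likewise with $\Phi'$. Given $i$ and small $\e$, part (2) gives $i'$ such that $\Phi T_i\to\Phi T_{i'}$ factors through $A_\e$. Given $j$, it gives $j'$ such that $\Phi'T_j\to\Phi'T_{j'}$ factors through some $A'_{\e'}$. The transition map then factors through
\[
\varinjlim\nolimits_l\hom\big(A'_{\e'},\,g\cone(A_\e\to\Phi T_l)[k]\big).
\]
By (2) and the long exact sequence, the dimension of this module is unchanged if the system $\Phi T_l$ is replaced by $(A_\eta)_{\eta\to0}$. So it is $\lesssim m(\Phi'\cE)\,m(\tau_{\le\phi+\e}\tau_{>\phi}\Phi\cE)$. This is independent of $j$, and tends to $0$ with $\e$ by Lemma~\ref{basic}(4).
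\end{proof}

\section{Compact endomorphisms}
We keep the notation of Proposition~\ref{approx}.

\begin{prop}\label{descent}
For every $\Phi$ and every sufficiently small $\e>0$ there is a map $u\colon\cE'\to\cE$ in $D^b(X)$ which identifies $\Phi\cE'$ with $\tau_{>\phi+\e}\Phi\cE$. Moreover $\cE'\otimes pM$ is a summand of some $T_i$, for a nonzero projection $p\in M$.
\end{prop}

We will forget the $M$-module structure and use cohesive modules whose fibres are Hilbert spaces. If such a module has finite-dimensional fibre cohomology, then locally it splits into a contractible part and a part of finite rank in form degree zero. By a partition of unity and the finiteness criterion, it is equivalent over relatively compact sets to a module of finite rank.

\begin{lemma}\label{fitting}
Let $T$ be a cohesive module on $X$ with Hilbert fibres. Let $\alpha$ be a closed endomorphism whose component of form degree zero is pointwise compact. Let $\lambda_0\in\C^*$ and $\beta=\alpha-\lambda_0$. Then the cone of each $\beta^c$ lies in $D^b(X)$. For some $c\geq1$ and some endomorphism $r$, we have $\beta^c(1+\beta r)=0$ up to homotopy.
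\end{lemma}
\begin{proof}
The first claim holds because $\beta$ is fibrewise Fredholm. Likewise the cone $K$ of $\lambda-\alpha$ on $X\times\C^*$ has coherent cohomology. By Remmert's theorem its support projects to an analytic subset of $\C^*$. This subset is bounded, hence discrete.

Put $w=\lambda-\lambda_0$ and restrict to a small disc around $w=0$. There $K$ is supported on $X\times\{0\}$, so some $w^c$ is null-homotopic on $K$. Hence $w^c=(w-\beta)R$ up to homotopy, for an endomorphism $R$ of the pullback of $T$. Let $r_k$ be the Taylor coefficients of $R$ in $w$. Comparing coefficients gives $\beta r_0=0$, then $r_{k-1}=\beta r_k$ for $0<k<c$, and $r_{c-1}=1+\beta r_c$. Take $r=r_c$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{descent}]
Take $i$ as in Proposition~\ref{approx}(3), and put $A=\tau_{>\phi+\e}\Phi\cE$. For small $\e$ there is $j\geq i$ such that the map $\kappa\colon T_i\to T_j$ becomes, under $\Phi$, a composite
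\[
\Phi T_i\xrightarrow{a}A_M\xrightarrow{a'}\Phi T_j
\]
over $\Phi\cE_M$.

\emph{Step 1: a compact endomorphism.} The annihilator of $o_{ji}$ has dimension greater than $\frac34$. Clearing denominators, we find a projection $q\in M^{\rm op}\vo M$ with $\tr(1-q)<\frac14$ which kills $o_{ji}$ already in $H^0(X,T_j^\vee\otimes F_i)$. So $u_jq$ lifts to a class $b\in H^0(X,T_j^\vee\otimes T_i)$.

Put $\bar T_k=T_k\otimes_ML^2M$, and identify $L^2(M^{\rm op}\vo M)$ with the Hilbert--Schmidt operators on $L^2M$. Then $b$ is a pointwise Hilbert--Schmidt morphism $\bar T_j\to\bar T_i$ with $u_ib=(1\otimes q)u_j$ up to homotopy. Under this identification $1$ becomes an orthogonal projection of rank one, at distance less than $\frac12$ from $q$. So the operator $q$ has a simple eigenvalue $\lambda_0\ne0$. Choose an eigenvector $\xi\in L^2M$ and an eigencovector $\tr(\eta\,\cdot)$, with $\eta\in L^2M$ and $\tr(\eta\xi)=1$. We write $\eta$ also for the covector.

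\emph{Step 2: a coherent object.} Apply Lemma~\ref{fitting} to $\alpha=b\kappa$. Let $\iota\colon\cE'\to\bar T_i$ be the fibre of $\beta^c$, and put $u=\eta u_i\iota\colon\cE'\to\cE$. We claim:
\begin{equation}\label{two}
u\otimes\xi\text{ factors through }u_i,\qquad\eta u_j\text{ factors through }u.
\end{equation}
Indeed, $(q-\lambda_0)^cu_i\iota=u_i\beta^c\iota=0$, so $u_i\iota=u\otimes\xi$. Next, $1+\beta r$ factors through $\iota$, and $\eta u_i\beta=0$. So $\eta u_i$ factors through $u$, and hence so does $\eta u_j=\lambda_0^{-1}\eta u_ib$.

The category $D^b(X)$ is Hom-finite and Krull--Schmidt. Discard a maximal summand of $\cE'$ on which $u$ vanishes. This preserves \eqref{two}, and afterwards every $f\in\End(\cE')$ with $uf=0$ lies in the radical.

\emph{Step 3: restoring the coefficients.} The complexes $\Hom^\bullet(\cE'_M,F_i)$ and $\Hom^\bullet(T_j,\cone(u)_M)$ are perfect over $M$. Their Hilbert versions are obtained by tensoring with $L^2M\subset\cU(M)$. So \eqref{two} says that $[u]\xi=0$ and $\eta[u_j]=0$ in their cohomology tensored with $\cU(M)$. Clear denominators on the right of $\xi$ and on the left of $\eta$. We get $\xi_0,\eta_0\in M$ with $\eta_0\xi_0\ne0$, and $M$-linear maps
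\[
\iota_0\colon\cE'_M\to T_i,\qquad\pi_0\colon T_j\to\cE'_M,\qquad u_i\iota_0=u\otimes\xi_0,\qquad(u\otimes1)\pi_0=(1\otimes\eta_0)u_j.
\]
After multiplying $\xi_0$ on the right, we may assume that $p=\eta_0\xi_0$ is a nonzero projection.

The element $\theta=\pi_0\kappa\iota_0\in\End(\cE')\otimes M$ satisfies $(u\otimes1)\theta=u\otimes p$. So $\theta\equiv1\otimes p$ modulo the radical of $\End(\cE')$, and $p\theta p$ is an automorphism of $\cE'\otimes pM$. Thus $\cE'\otimes pM$ is a summand of $T_i$, and $\Phi\cE'\otimes pM$ is a summand of $A_M$.

It follows that $\Phi\cE'\in\cD_{>\phi+\e}$, so $\Phi u$ lifts uniquely to $v\colon\Phi\cE'\to A$. Put $w=\Phi(\pi_0)a'$. Uniqueness of lifts gives
\[
(v\otimes1)w=1\otimes\eta_0,\qquad w(v\otimes\xi_0)=\Phi\theta.
\]
Let $K$ and $K'$ be the kernel and cokernel of $\Ext^*(G,v)$. The first identity shows that $K'\otimes\eta_0M=0$, and the second that $K\otimes pM=0$. The map $v$ does not involve $M$, and dimensions multiply under external tensor products. So $K=K'=0$ and $v$ is an isomorphism.
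\end{proof}

\part{Proof of the main theorem}\label{p4}

\section{The slicing}
Fix one resolution as in Proposition~\ref{res}(3). From now on let $\Phi$ be the direct sum, over a common factor, of the functors $\Phi_s$ occurring in it and of those with kernels dual to the $\Psi_s$. By \eqref{adj} and Section~\ref{s:coeff},
\begin{equation}\label{masshom}
\dim\Ext^*(\cE,\cF)\lesssim m(\Phi\cE)\,m(\Phi\cF)\qquad\text{for }\cE,\cF\in D^b(X).
\end{equation}
Taking $\cF=\cE$, we find $c>0$ with $m(\Phi\cE)\ge c$ for all $\cE\ne0$. Write $\phi^\pm(\cE)=\phi^\pm(\Phi\cE)$.

\begin{lemma}\label{indep}
For any $\Phi'$ of slope $\Omega$, the object $\Phi'\cE$ has phases in $[\phi^-(\cE),\phi^+(\cE)]$. If $\phi^-(\cE)>\phi^+(\cF)$, then $\Hom(\cE,\cF)=0$.
\end{lemma}
\begin{proof}
Apply Proposition~\ref{descent} to $\Phi\oplus\Phi'$. Since $\Phi$ kills no nonzero object, we get $\cE'=0$ when $\phi\ge\phi^+(\cE)$, and $\cE'=\cE$ when $\phi+\e<\phi^-(\cE)$. This proves the first claim.

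For the second, take $\phi=\phi^+(\cF)$. Then $\cE\otimes pM$ is a summand of an iterated extension of cells. For a cell, $\hom(\Psi P,\cF)=\hom(P,\Phi'\cF)=0$ by the first claim and Proposition~\ref{Y}(1). Hence $\hom(\cE\otimes pM,\cF)=0$. Its dimension is $\tr(p)\dim\Hom(\cE,\cF)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Declare $\cE$ to be semistable of phase $\phi$ if $\Phi\cE$ is. Lemma~\ref{indep} gives the vanishing of morphisms. If $\phi^-(\cE)<\phi^+(\cE)$, Proposition~\ref{descent} splits $\cE$ at an intermediate phase into two nonzero objects. Their values of $m\circ\Phi$ are at least $c$ and add up to $m(\Phi\cE)$. So repeated splitting terminates and gives a Harder--Narasimhan filtration.

Let $r$ be the rank of the kernel of $\Phi$. For $A\in D^b(Y)$, the $L^2$-index theorem \cite{Sch} gives
\begin{equation}\label{index}
\chi(A\otimes\Phi\cE)=r\int_{X\times Y}\ch(A)\,e^{\Omega}\ch(\cE).
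\end{equation}
The critical value of $\Omega(x,y)-i|y|^2$ in $y$ is $-B(x)-i|x|^2$. Integrating over $Y$ therefore gives
\[
Z(\Phi\cE)=r\int_Ye^{-i\omega_Y}\cdot\int_Xe^{-B-i\omega}\ch(\cE),
\]
a fixed nonzero multiple of $Z_{B,\omega}(\cE)$. After rotating and rescaling, (S1) shows that the slicing is compatible with $Z_{B,\omega}$.

Since $E=\C/\Z[i]$, algebraic classes span $\bigoplus_pH^{p,p}(Y)$. The correspondence $e^\Omega$ maps $\bigoplus_pH^{p,p}(X)$ isomorphically onto this space, because $\langle x,y\rangle$ is a perfect pairing. So \eqref{index} gives $\|\ch\cE\|\lesssim\rho(\Phi\cE)$. With (S2) this proves (1). The mass $m_\sigma$ is comparable to $m\circ\Phi$, so (3) follows from \eqref{masshom}.

Composing $\Phi$ with a translation or a flat twist does not change its slope. So $\sigma$ is invariant by Lemma~\ref{indep}. The object $\Phi\cO_x$ is a semihomogeneous bundle $U$ of slope $0$, and $U=g_{U\boxtimes\cO}(\cO_Y)$. By Propositions~\ref{Y}(2) and~\ref{res}(1) it is semistable, of a phase independent of $x$. We choose the rotation so that this phase is $1$.

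Stability of $\cO_x$ follows by the argument of \cite{FLZ}. The divisible group $\mathrm{Pic}^0(X)$ permutes the finitely many stable factors of $\cO_x$, so it fixes each of them. Let $f\colon S\to X$ desingularize a component of the support of a cohomology sheaf of such a factor. Taking determinants on $S$ shows that $f^*P$ is trivial for all $P\in\mathrm{Pic}^0(X)$. Then $f$ lifts to the universal cover of $X$, so it is constant. Each factor thus has finite support, and its central charge is a negative integer. These integers add up to $-1$, so there is only one factor. This proves (2).
\end{proof}

\end{document}
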